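\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathfrak m}\newcommand{\cO}{\mathscr O}\newcommand{\cT}{\mathscr T}
\newcommand{\cF}{\mathscr F}\newcommand{\cG}{\mathscr G}\newcommand{\cJ}{\mathscr J}
\newcommand{\cX}{\mathfrak X}\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\sd}{s^{\mathrm{diff}}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
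\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ini}{in}\DeclareMathOperator{\ord}{ord}

\title[Differential signature and uniformization]{Differential signature, normalized volume and uniformization of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x\in X$ be a complex klt singularity of dimension $d$. We prove that its differential signature is at most its normalized volume divided by $d^d$, and that the two numbers agree exactly when $x\in X$ is a quotient singularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $x\in X$ be a klt singularity of dimension $d$, with local ring $(R,\m)$. The following two numbers measure how far it is from being smooth.
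\begin{enumerate}[label=(\Roman*)]
\item The \emph{differential signature} of Brenner, Jeffries and N\'u\~nez-Betancourt \cite{BJN} is an analogue of the $F$-signature in characteristic zero. Write $D^k$ for the $\C$-linear differential operators of order at most $k$ on $R$, and set
\[ \m^{\la k+1\ra}=\{f\in R\mid D^kf\subset\m\},\qquad \sd(x,X)=\limsup_{k\to\infty}\frac{\dim_\C R/\m^{\la k\ra}}{k^d/d!}. \]
\item The \emph{volume density} comes from K-stability. It is defined from Li's normalized volume \cite{Li18} by
\[ \theta(x,X)=d^{-d}\,\nvol(x,X),\qquad \nvol(x,X)=\inf_v A_X(v)^d\vol(v), \]
where $v$ runs over the real valuations centered at $x$ and $A_X$ is the log discrepancy.
\end{enumerate}
If $G\subset\mathrm{GL}_d(\C)$ is finite and contains no reflection, both numbers equal $1/|G|$ at the origin of $\C^d/G$. In general they differ. On the cone over a smooth quadric they are $2^{1-d}$ and $2(1-1/d)^d$. On the cone over a smooth cubic surface the first one vanishes \cite{Mal}, while the second is $1/9$.

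It is shown in \cite{BJN} that $\sd\le1$, and Jeffries and Smirnov \cite{JS} bound the order of the local \'etale fundamental group by $1/\sd$. These results leave open which singularities are extremal. They also give no information beyond $\sd\le 1$ when the fundamental group is trivial. One would like a geometric bound whose equality case is a uniformization theorem, as it is for the Miyaoka--Yau inequality. We give such a bound for all klt singularities.

\begin{setup}\label{setup}
Let $x$ be a closed point of a complex variety $X$ of dimension $d\ge2$ with klt singularities; in particular $K_X$ is $\Q$-Cartier. Let $v$ be the valuation minimizing the normalized volume, scaled so that $A_X(v)=d$. Thus $\theta(x,X)=\vol(v)$.
\end{setup}

\subsection*{The inequality}
At a smooth point $v$ is the order of vanishing, and an operator of order $k$ lowers it by at most $k$. This remains true in general.

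\begin{bigthm}[Bound for the differential signature]\label{A}
In Setup~\ref{setup}, we have $v(Pf)\ge v(f)-k$ for all $P\in D^k$ and $f\in R$. Consequently,
\begin{equation}\label{main}
\sd(x,X)\le\theta(x,X).
\end{equation}
\end{bigthm}

\subsection*{The equality case}
Our main result describes the singularities for which \eqref{main} is an equality.

\begin{bigthm}[Uniformization of extremal singularities]\label{B}
In Setup~\ref{setup}, assume that equality holds in \eqref{main}. Then the analytic germ $(X,x)$ is isomorphic to $(\C^d/G,0)$ for a finite subgroup $G\subset\mathrm{GL}_d(\C)$.
\end{bigthm}

The converse holds too. Let $\pi_1^{\reg}(x,X)$ be the fundamental group of the smooth locus of a small neighborhood of $x$. It is finite by \cite{Bra}.

\begin{cor}[Characterization of quotient singularities]\label{C}
In Setup~\ref{setup}, the following are equivalent:
\begin{enumerate}
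\item $\sd(x,X)=\theta(x,X)$;
\item $x\in X$ is a quotient singularity;
\item $\sd(x,X)=1/|\pi_1^{\reg}(x,X)|$.
\end{enumerate}
\end{cor}

We know of no earlier comparison between $\sd$ and $\theta$; for the parallel problem about the limit $F$-signature, see \cite{LP}. The closest uniformization theorems concern Fano varieties and pairs that attain equality in a Miyaoka--Yau inequality \cite{GKP22,DGP,Dai,HI}. The local problem differs from them in three respects.
\begin{itemize}
\item The hypothesis is an asymptotic count of operators, and it involves no Chern class.
\item The valuation $v$ may be irrational, and then it determines no Fano variety.
\item The valuation $v$ degenerates $X$ to a cone $X_0$, and uniformizing $X_0$ is not enough. For example, the threefold $z_1^2+z_2^2+z_3^2+z_4^5=0$ is not a quotient singularity, although its cone is $\C\times\C^2/\{\pm1\}$.
\end{itemize}

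Theorem~\ref{A} comes from the semistability of the tangent sheaf of $X_0$. We deduce the latter from Tian's slope estimate, in the singular form given in \cite{HI}. In the equality case, symbols of operators give many symmetric tensors of almost minimal weight. From these we build a flat subsheaf of a symmetric power, using the Ohsawa--Takegoshi theorem and Viehweg's fibre product trick. Multiplier ideals are used to produce positive or flat subsheaves in a similar way in \cite{PT,CCP}. Passing from flatness to smoothness by the Lipman--Zariski theorem is the method of \cite{GKP16}. A second extension argument then shows that the degeneration is trivial. Two of the results we quote, Theorems~\ref{tian} and~\ref{flat}, are cited from arXiv versions.

\section{Generalities on Fano cones}

Square brackets indicate reflexive hulls, as in $\Sym^{[k]}\cT$ or $\cT^{[k]}=(\cT^{\otimes k})^{\vee\vee}$.

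\subsection{Stable degeneration}

Let $M\subset\R$ be a finitely generated subgroup containing $1$. Let $Z=\Spec B$ be a klt affine variety of dimension $d$, where $B=\bigoplus_{\chi\in M}B_\chi$ is graded with $B_0=\C$ and $B_\chi=0$ for $\chi<0$. The torus $\mathbb T$ with character group $M$ acts on $Z$. The \emph{Reeb cone} is the open set of those $\eta\in\Hom(M,\R)$ that are positive on the nonzero weights of $B$. Each such $\eta$ defines a valuation $\wt_\eta(\sum f_\chi)=\min\{\la\chi,\eta\ra\mid f_\chi\ne0\}$ centered at the vertex. The inclusion $M\subset\R$ is an element $\xi$ of the Reeb cone.

\begin{defi}[Minimal cones]
We call $Z$ a \emph{minimal cone} if $\wt_\xi$ minimizes the normalized volume at the vertex and has log discrepancy $d$.
\end{defi}

These are the K-semistable Fano cones, graded by the values of their minimizer.

\begin{thm}[{\cite{Blu,Xu,LX,XZ21,XZ25}}]\label{sd}
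The minimizer $v$ of Setup~\ref{setup} exists and is unique. The ring $R_0=\mathrm{gr}_vR$ is finitely generated, and $X_0=\Spec R_0$ is a minimal cone.
\end{thm}

For the rest of this section, $Z$ is a minimal cone and $\theta=\vol(\wt_\xi)$. If $\omega_Z^{[r]}$ has a generator of weight $r\kappa$, then $A_Z(\wt_\eta)=\la\kappa,\eta\ra$ by \cite{LX}. Taking $\eta=\xi$ gives $\kappa=d\in M$.

Let $\cT$ be the module $\Der(B)$ with the following shifted grading: \emph{a derivation that maps each $B_\lambda$ to $B_{\lambda+\chi}$ has weight $\chi+1$}. Then a reflexive power of $\det\cT$ is isomorphic to $B$ as a graded module.

Fix a norm on $M\otimes\R$. There is a constant $C$ such that
\begin{equation}\label{norm}
\|\chi\|\le Ck\quad\text{for every weight $\chi\le k$ of $\Sym^{[k]}\cT$ and every $k\ge1$.}
\end{equation}
Indeed, the weights $\lambda$ of $B$ satisfy $\|\lambda\|=O(\lambda)$, and a nonzero tensor is nonzero on some product of differentials of homogeneous generators of $B$.

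\subsection{Degrees and projective models}

For a finitely generated graded module $\cG$, set $H_\cG(t)=\sum_\chi\dim\cG_\chi\,e^{-t\la\chi,\eta\ra}$. Define $\deg_\eta\cG$ by
\[ H_\cG(t)/H_B(t)=\rk\cG+t\deg_\eta\cG+O(t^2)\qquad(t\to0^+). \]
This is a rational function of $\eta$ with rational coefficients. It is continuous on the Reeb cone and homogeneous of degree one. It is additive in $\cG$ and ignores subsets of codimension two, so $\deg_\eta\cG=\deg_\eta\det\cG$. In particular $\deg_\eta\cT=0$.

An invariant effective divisor $E\neq0$ has degree $\deg_\eta E:=\deg_\eta\cO_E>0$. Comparing Hilbert series gives
\begin{equation}\label{compare}
\deg_\eta E\le C_\eta\deg_\xi E,\qquad\text{with $C_\eta$ independent of $E$.}
\end{equation}
If $\cG$ is reflexive of rank one and has a nonzero element of weight $\chi$ with divisor $E$, then
\begin{equation}\label{degsec}
\deg_\eta\cG=\deg_\eta E-\la\chi,\eta\ra.
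\end{equation}

For large odd integers $\ell$, choose $\eta_\ell\in\Hom(M,\Z)$ with $\eta_\ell/\ell\to\xi$. Grade $B[u_1,u_2,u_3]$ by $\eta_\ell$ on $B$ and by giving the $u_i$ the pairwise coprime degrees $\ell,\ell+1,\ell+2$. The resulting $\C^*$-action on $Y=Z\times\A^3$ is free wherever two of the $u_i$ are nonzero, hence in codimension one. Therefore
\[ S_\ell=\mathrm{Proj}\,B[u_1,u_2,u_3] \]
is a klt Fano variety of dimension $d+2$, without boundary. It carries an ample $\Q$-Cartier Weil divisor $L$ with section ring $B[u_1,u_2,u_3]$, and $-K_{S_\ell}\sim_\Q a_\ell L$. Here $a_\ell=A_Z(\wt_{\eta_\ell})+3\ell+3$, and $L^{d+2}$ is the volume of the grading valuation of $Y$. Thus
\begin{equation}\label{limits}
a_\ell/\ell\to d+3,\qquad \ell^{d+3}L^{d+2}\to\theta.
\end{equation}
A reflexive graded $B$-module $\cG$ gives a reflexive sheaf $\cG_\ell$ on $S_\ell$, whose twist by $jL$ has space of sections $\cG[u_1,u_2,u_3]_j$. We normalize slopes by $\mu=c_1\cdot L^{d+1}/(\rk\cdot L^{d+2})$, so that $\mu(\cG_\ell)=\deg_{\eta_\ell}\cG/\rk\cG$.

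\subsection{Semistability of the tangent sheaf}

Let $S$ be a klt Fano variety of dimension $n$. Write $\delta'(S)=\min\{1,\delta(S)\}$, where $\delta$ is the stability threshold \cite{BJ}. Let $\mathscr V$ be the extension of the tangent sheaf by $\cO_S$ with class $c_1(S)$. The next estimate is due to Tian \cite{Tian} for manifolds. For singular varieties it is \cite[Thm.~3.1]{HI}, where it is credited to Xu and Zhuang and also proved by the method of \cite{DGP}.

\begin{thm}\label{tian}
Every subsheaf $\cF\subset\mathscr V$ of rank $r\ge1$ satisfies
\[ c_1(\cF)\cdot(-K_S)^{n-1}\le\Big(1-\delta'(S)+\frac{r\,\delta'(S)}{n+1}\Big)(-K_S)^n. \]
\end{thm}

\begin{lem}\label{delta}
We have $\delta'(S_\ell)\to1$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
Set $N=d+3$. The volume density of a klt singularity is at least that of any normal Cartier divisor through the point \cite{LZ}. Hence $\nvol(0,Y)\ge N^N\theta$.

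Let $E$ be a divisor over $S_\ell$. Let $\nu$ be the limit distribution of the normalized vanishing orders of sections of multiples of $L$ along $E$, and let $\bar u$ be its mean. The measure $\nu$ is supported in $[0,N\bar u]$ by \cite{BJ}. Suppose that $A_{S_\ell}(E)\le(1-\gamma)a_\ell\bar u$ for some $0<\gamma<1$. The valuation $w_t(\sum f_j)=\min_j(j+t\ord_Ef_j)$ on $Y$ satisfies, as in \cite{Li17},
\[ A_Y(w_t)=a_\ell+tA_{S_\ell}(E),\qquad \vol(w_t)=L^{d+2}\int(1+tu)^{-N}d\nu(u). \]
With $\tau=t\bar u$, the integral is at most $1-N\tau+N^2(N+1)\tau^2/2$. So
\[ N^N\theta\le A_Y(w_t)^N\vol(w_t)\le a_\ell^NL^{d+2}\exp\big(-N\gamma\tau+N^2(N+1)\tau^2/2\big). \]
For $\tau=\gamma/(N(N+1))$, the exponential is $\exp(-\gamma^2/(2N+2))$. Since $a_\ell^NL^{d+2}\to N^N\theta$ by \eqref{limits}, this is impossible for fixed $\gamma$ and large $\ell$.
\end{proof}

\begin{prop}[Semistability]\label{ss}
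There are positive numbers $\gamma_\ell\to0$ such that $\mu_{\max}\big((\cT^{[k]})_\ell\big)\le k\ell\gamma_\ell$ for all $k$. Consequently, every graded submodule of a finite direct sum of modules $\cT^{[k]}$ has $\deg_\xi\le0$. In particular, all weights of $\cT^{[k]}$ are nonnegative.
\end{prop}

\begin{proof}
Away from codimension two, the sheaf of $\C^*$-invariant vector fields of $Y$ is the Atiyah extension of $L$ on $S_\ell$. It is therefore isomorphic to $\mathscr V$. It contains the twist of $\cT_\ell$ by $\la1,\eta_\ell\ra L$. Theorem~\ref{tian} gives
\[ \mu_{\max}(\cT_\ell)\le a_\ell\Big(1-\delta'(S_\ell)+\frac1{d+3}\Big)-\la1,\eta_\ell\ra. \]
The right-hand side is $o(\ell)$ by \eqref{limits} and Lemma~\ref{delta}. In characteristic zero, $\mu_{\max}$ is additive under reflexive tensor products. This proves the first claim. The second follows because $\ell^{-1}\deg_{\eta_\ell}\to\deg_\xi$. For the last one, a free submodule generated in weight $\chi$ has $\deg_\xi=-\chi$.
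\end{proof}

\subsection{Counting tensors}

For a subspace $W\subset\Sym^{[k]}\cT$, let $\rk W$ be the rank of the submodule that it generates.

\begin{lem}\label{count}
There is a constant $C$ with the following property. Let $0<\eps\le1$, let $k$ be large in terms of $\eps$, and let $W\subset\Sym^{[k]}\cT$ be spanned by homogeneous elements of weight at most $\eps k$. Then $\dim W\le C(\eps k)^d\rk W$.
\end{lem}

\begin{proof}
Using \eqref{norm}, fix $\ell$ in terms of $\eps$ so large that $\gamma_\ell\le\eps$, that $\ell^{d+3}L^{d+2}\le2\theta$, and that $\la\chi,\eta_\ell\ra\le2\ell\eps k$ for all weights $\chi$ in question. Let $\cG$ be the saturated submodule generated by $W$, and let $r$ be its rank. Multiply $W$ by the monomials in $u_1,u_2,u_3$ of ordinary degree at most $\eps k$. This gives
\[ \tfrac16(\eps k)^3\dim W\le\sum_{j\le5\ell\eps k}h^0\big(S_\ell,\cG_\ell(jL)\big). \]
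By Proposition~\ref{ss} we have $\mu_{\max}(\cG_\ell(jL))\le\ell\eps k+j$, so the terms with $j<-\ell\eps k$ vanish.

For the others we use Langer's estimate \cite[Thm.~3.3]{Lan}. On a normal projective $n$-fold with a very ample divisor $H$, a torsion-free sheaf of rank $r$ whose maximal $H$-slope is $\mu H^n\ge0$ has at most $rH^n\binom{\mu+\log(r+1)+n}{n}$ independent sections. Take for $H$ a fixed multiple of $L$, and note that $\log(r+1)=O(\log k)$. For large $k$, each term is then at most $rL^{d+2}(7\ell\eps k)^{d+2}$. There are at most $7\ell\eps k$ terms, so the sum is at most $2\theta r(7\eps k)^{d+3}$.
\end{proof}

\begin{defi}[Extremal sequences]
An \emph{extremal sequence} on $Z$ is a sequence of subspaces $W_j\subset\Sym^{[k_j]}\cT$, spanned by homogeneous elements of weight at most $\eps_jk_j$, such that $k_j\to\infty$, $\eps_j\to0$ and $\rk W_j\ge c\,k_j^{d-1}$ for some $c>0$.
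\end{defi}

\section{Degeneration of differential operators}

We work in Setup~\ref{setup}, and $\cT$ now refers to $X_0$. Choose $z_1,\dots,z_e\in\m$ whose initial forms generate $R_0$, and set $w_i=v(z_i)$. We may assume that the initial forms $\bar y_i$ of $y_1=z_1,\dots,y_d=z_d$ are algebraically independent. Then each $P\in D^k$ can be written uniquely as $P=\sum_{|\alpha|\le k}b_\alpha\partial_y^\alpha$ with $b_\alpha\in R$.

\subsection{Initial forms}

\begin{lem}\label{init}
Let $0\ne P\in D^k$. The number $v(P)=\inf_{f\neq0}(v(Pf)-v(f))$ is finite, and $P$ induces a nonzero operator $P_0$ of order at most $k$ on $R_0$ which shifts weights by $v(P)$. Moreover,
\[ v(P)=\min_\alpha\big(v(b_\alpha)-\alpha\cdot w\big),\qquad P_0=\sum\ini(b_\alpha)\,\partial_{\bar y}^\alpha, \]
where the sum is over the indices attaining the minimum.
\end{lem}

\begin{proof}
The valuation ideals of $v$ define the $\m$-adic topology, by the Izumi inequality of \cite{Li18}, and $P$ is continuous for this topology. Every $f\in R$ is a limit of polynomials in $z_1,\dots,z_e$ all of whose monomials have weight at least $v(f)$.

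On the polynomial ring in $e$ variables, write $P$ as $\sum_{|\beta|\le k}a_\beta\partial_z^\beta$ with $a_\beta\in R$, and let $\lambda=\min(v(a_\beta)-\beta\cdot w)$. By the above, $v(Pf)\ge v(f)+\lambda$ for all $f$. Hence $P$ induces an operator $P_0$ on $R_0$ which shifts weights by $\lambda$, and its order is at most $k$. Its composition with the surjection from the polynomial ring is the sum of the terms $\ini(a_\beta)\partial_z^\beta$ attaining the minimum. This sum is nonzero, so $v(P)=\lambda$.

A nonzero operator on $R_0$ has nonzero restriction to $\C[\bar y]$, because the field extension is separable algebraic. So $v(P)$ and $P_0$ can be computed on $\C[y]$, which gives the last two formulas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $i\le k$ be the order of $P_0$. Its principal symbol is a nonzero element of $\Sym^{[i]}\cT$ of weight $v(P)+i$. Proposition~\ref{ss} gives
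\begin{equation}\label{key}
v(P)\ge-i\ge-k.
\end{equation}
Hence $\{v>k\}\subset\m^{\la k+1\ra}$, and comparing colengths gives \eqref{main}.
\end{proof}

Write $p_l$ for the vector field $\partial/\partial y_l$. For a nonzero rational symmetric tensor $\sigma=\sum_{|\alpha|=i}b_\alpha p^\alpha$, define $v(\sigma)$ and $\ini(\sigma)$ by the formulas of Lemma~\ref{init}. We call $\sigma$ \emph{regular} if it is regular on the smooth locus of $\Spec R$.

Fix $0\ne g\in R$ such that $gp_l\in\Der(R)$ for all $l$. Lemma~\ref{init}, applied to $gp_l$, shows that $v(p_lf)\ge v(f)-w_l$, and that the term of this weight is $\partial\ini(f)/\partial\bar y_l$. It follows that
\begin{equation}\label{eval}
v\big(\sigma(df_1,\dots,df_i)\big)\ge v(\sigma)+\textstyle\sum v(f_a),
\end{equation}
and that the term of this weight is $\ini(\sigma)(d\ini f_1,\dots,d\ini f_i)$. If $\sigma$ is regular, this term lies in $R_0$. So $\ini(\sigma)$ is then an element of $\Sym^{[i]}\cT$, of weight $v(\sigma)+i$.

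\begin{lem}\label{poles}
For $P=\sum b_\alpha\partial_y^\alpha\in D^k$, set $\sigma_i(P)=\sum_{|\alpha|=i}b_\alpha p^\alpha$. Then $g^{k-i}\sigma_i(P)$ is regular.
\end{lem}

\begin{proof}
Let $\nabla$ be the flat rational connection with $\nabla dy_l=0$. Then $Pf=\sum_i\la\sigma_i(P),\nabla^if\ra$. In local coordinates at a smooth point, the Christoffel symbols of $\nabla$ become regular after multiplication by $g$. By induction, $\nabla^if=\partial^if+\sum_{j<i}\Gamma_{ij}\partial^jf$ with $g^{i-j}\Gamma_{ij}$ regular. The part of order $j$ of $P$ in these coordinates is regular, and it equals $\sigma_j(P)+\sum_{i>j}\Gamma_{ij}\sigma_i(P)$. We conclude by descending induction on $j$.
\end{proof}

\subsection{Tensors in the equality case}

\begin{prop}\label{extremal}
If equality holds in \eqref{main}, then $X_0$ has an extremal sequence $(W_j)$ in which every $W_j$ is spanned by initial forms of regular tensors.
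\end{prop}

\begin{proof}
Below, $c_1,c_2,c_3$ are positive constants independent of $\eps$ and $k$. Fix a small $\eps>0$. Let $k$ run through a sequence along which $\dim R/\m^{\la k+1\ra}=(\theta+o(1))k^d/d!$, where $\theta=\vol(v)$. The ideal $\{v\ge(1-\eps)k\}$ has colength $(\theta(1-\eps)^d+o(1))k^d/d!$. So it contains elements $f_1,\dots,f_r$ that are linearly independent modulo $\m^{\la k+1\ra}$, with $r\ge c_1\eps k^d$.

By the definition of $\m^{\la k+1\ra}$, there are $P_1,\dots,P_r\in D^k$ such that the matrix $(P_af_b)$ is invertible modulo $\m$. After an $R$-linear change of the $P_a$, it is the identity matrix. Let $\Lambda\subset R$ be a vector space complement to $\{v>\eps k\}$, and set $\mathcal N=\bigoplus_a\Lambda P_a$. Then $\dim\mathcal N\ge c_2\eps^{d+1}k^{2d}$. If $P=\sum g_aP_a\in\mathcal N$ and $g_a\ne0$, then $Pf_a=g_a$. Therefore
\[ v(P)\le-(1-2\eps)k\qquad\text{for all }0\ne P\in\mathcal N. \]

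Let $I$ be the set of integers in $[(1-2\eps)k,k]$. By \eqref{key}, the order $i$ of $P_0$ lies in $I$, and $v(\sigma_i(P))=v(P)$ for this $i$. By Lemma~\ref{poles}, the linear map $P\mapsto(g^{k-i}\sigma_i(P))_{i\in I}$ sends every nonzero $P\in\mathcal N$ to a tuple of regular tensors, one of which has valuation at most
\[ \lambda=-(1-2\eps)k+2\eps k\,v(g). \]
Let $W^i$ be the span of the initial forms of regular tensors of order $i$ and valuation at most $\lambda$. Taking initial forms of tuples, we get $\sum_{i\in I}\dim W^i\ge\dim\mathcal N$. So $\dim W^i\ge\frac13c_2\eps^dk^{2d-1}$ for some $i\in I$. The weights of $W^i$ are at most $\lambda+i\le4(1+v(g))\eps i$. Lemma~\ref{count} now gives $\rk W^i\ge c_3i^{d-1}$ for large $k$. It remains to let $\eps$ tend to zero.
\end{proof}

\section{Extension of symmetric tensors}

\subsection{Linear systems on projective space}

Let $W$ be a nonzero space of forms of degree $k$ on $\C^d$. Let $\sigma_1,\dots,\sigma_r$ span $W$, and let $\mathfrak b\subset\cO_{\PP^{d-1}}$ be its base ideal. Set
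\[ F_m(W)=H^0\big(\PP^{d-1},\cO(m)\otimes\cJ(\mathfrak b^{(m+d)/k})\big). \]
For a form $q$ of degree $m$, polar coordinates give
\begin{equation}\label{polar}
\int_{\C^d}\frac{|q|^2}{(1+\sum|\sigma_a|^2)^{(m+d+1)/k}}=C_{d,k,m}\int_{|p|=1}\frac{|q|^2}{(\sum|\sigma_a|^2)^{(m+d)/k}}.
\end{equation}
These integrals are finite exactly when $q\in F_m(W)$.

\begin{lem}\label{linsys}
Given $c>0$ and $e\ge1$, there are $m_0$ and $k_0$ with the following property. If $k\ge k_0$, $m\ge m_0$ and $\dim W\ge ck^{d-1}$, then there is a form $s\ne0$ such that $F_m(W)$ contains the product of $s$ with every form of degree $e$.
\end{lem}

\begin{proof}
Take a log resolution of $\mathfrak b$, on which $\mathfrak b$ becomes $\cO(-E)$. Let $H$ be the pulled-back hyperplane class and set $N=H-E/k$, which is nef. If the image of the map defined by $W$ has dimension $j$, then its degree is at least $\dim W-j$ and at most $(kN)^jH^{d-1-j}\le k^j$. For large $k$ this forces $j=d-1$ and $N^{d-1}\ge c/2$.

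As $N^{d-2}H\le1$, Siu's inequality \cite[Thm.~2.2.15]{Laz} shows that $N-\gamma H$ is big for a fixed rational number $0<\gamma<c/(2d)$. So there is an effective $\Q$-divisor $\Delta$ on $\PP^{d-1}$, of degree $(m+d)(1-\gamma)$, whose pull-back dominates $(m+d)E/k$. In particular $\cJ(\Delta)\subset\cJ(\mathfrak b^{(m+d)/k})$.

By Nadel vanishing, $\cJ(\Delta)(l)$ has no higher cohomology for $l>m-\gamma(m+d)$. Its Hilbert polynomial cannot vanish at $d$ consecutive integers. Hence $\cJ(\Delta)(m-e)$ has a nonzero section $s$ as soon as $\gamma(m+d)>e+d$.
\end{proof}

\subsection{Generation of tensor powers}

We use the extension theorem in its original form.

\begin{thm}[{\cite{OT}}]\label{ot}
Let $\mathcal M$ be a Stein manifold, $\varphi$ a plurisubharmonic function, and $t$ a holomorphic function with $dt\ne0$ along $\{t=0\}$. Let $\alpha$ be a holomorphic form of top degree on $\{t=0\}$ with $\int|\alpha|^2e^{-\varphi}<\infty$. Then there is a holomorphic form $\tilde\alpha$ of top degree on $\mathcal M$, equal to $\alpha\wedge dt$ along $\{t=0\}$, with $\int|\tilde\alpha|^2e^{-\varphi}(1+|t|^2)^{-2}<\infty$.
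\end{thm}

Let $Z$ be a minimal cone such that $\omega_Z$ has a homogeneous generator $\Theta$. Let $W\subset\Sym^{[k]}\cT$ be spanned by nonzero homogeneous elements $\sigma_a$ of weights $\chi_a$. We view tensors as functions on $T^*Z_\reg$. Evaluation at $z\in Z_\reg$ gives a space $W_z$ of forms on $T_z^*Z$. By generic restriction of multiplier ideals \cite[Thm.~9.5.35]{Laz}, the spaces $F_m(W_z)$ form an algebraic subbundle of $\Sym^mT_Z$ over a dense open set $U$. Let $\cF_m(W)\subset\Sym^{[m]}\cT$ be the corresponding saturated submodule. It is graded because $W$ is $\mathbb T$-stable.

\begin{prop}\label{gen}
Let $\eta$ be in the Reeb cone and set $\beta=\max_a\la\chi_a,\eta\ra/k$. There is a constant $C$ such that, for all $n$, the module $\cF_m(W)^{[n]}$ is generically generated by homogeneous elements whose weights satisfy
\[ \la\chi,\eta\ra\le n(m+d)\beta+C. \]
\end{prop}

\begin{proof}
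Choose algebraically independent homogeneous $y_1,\dots,y_d\in B$, of weights $w_i$. Shrink $U$ so that it is affine and $y\colon U\to\C^d$ is \'etale. Let $\mathcal M$ be the $n$-fold fibre product of $T^*Z_\reg$ over $Z_\reg$, with points $(z,p_1,\dots,p_n)$. The form $\Theta$ gives volume forms on the base and on the fibres, and hence trivializes $K_{\mathcal M}$. Set
\[ \varphi=\frac{m+d+1}k\sum_{i=1}^n\log\Big(1+\sum_a|\sigma_a(z,p_i)|^2\Big). \]
Fix $z_0\in U$ and $q_1,\dots,q_n\in F_m(W_{z_0})$. By \eqref{polar}, the function $q_1(p_1)\cdots q_n(p_n)$ on the fibre over $z_0$ is square integrable against $e^{-\varphi}$. Extend it by zero over the other points of $y^{-1}(y(z_0))$. Apply Theorem~\ref{ot} $d$ times over $U$, with the functions $y_i-y_i(z_0)$. We obtain a holomorphic extension $Q$ with
\begin{equation}\label{L2}
\int|Q|^2e^{-\varphi}\prod_i(1+|y_i|^2)^{-2}<\infty.
\end{equation}
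The weight is continuous and positive on $\mathcal M$, so $Q$ extends holomorphically to $\mathcal M$.

Let $\mathbb T$ act on $T^*Z_\reg$ so that a tensor of weight $\chi$ is an eigenfunction with character $\chi$. This action preserves the volume form of the fibres, since $\Theta^{-1}\in\det\cT$ has weight zero. Expand $Q$ in a Fourier series under the maximal compact subgroup of $\mathbb T$ and the rotations of the $n$ factors. Every term satisfies \eqref{L2}. The terms of degree $m$ in each $p_i$ are holomorphic eigensections of a reflexive graded module, hence they are algebraic. By Fubini's theorem they lie in $\cF_m(W)^{[n]}$. Their values at $z_0$ span a space containing $q_1\otimes\dots\otimes q_n$.

It remains to bound the weight $\chi$ of a nonzero such term $Q'$. Let $I(z)$ be the integral of $|Q'|^2e^{-\varphi}$ over the fibre above $z$, and let $t\ge0$. The flow $e^{t\eta}$ multiplies $|Q'|^2$ by $e^{2t\la\chi,\eta\ra}$, and it multiplies $\sum|\sigma_a|^2$ by at most $e^{2tk\beta}$. Rescaling each $p_i$ by $e^{-t\beta}$, we get
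\[ I(e^{t\eta}z)\ge e^{2t(\la\chi,\eta\ra-n(m+d)\beta)}I(z). \]
The flow expands the volume form of $Z$, and it multiplies $y_i$ by $e^{t\la w_i,\eta\ra}$. Now sum the integral \eqref{L2} for $Q'$ over the disjoint translates of a small ball at times $t=0,1,2,\dots$. The sum can converge only if $\la\chi,\eta\ra-n(m+d)\beta\le2\sum_i\la w_i,\eta\ra$.
\end{proof}

\subsection{A flatness criterion}

Let $S$ be a projective variety with an ample Cartier divisor $H$. A reflexive sheaf $\cF$ is \emph{weakly positive} if, for every $a\ge1$, there is $b\ge1$ such that $\Sym^{[ab]}\cF\otimes\cO_S(bH)$ is generically generated by global sections. The following result of Iwai, Matsumura and Zhong extends those of \cite{HP,HIM}; such sheaves are called pseudo-effective there.

\begin{thm}[{\cite{IMZ}}]\label{flat}
Let $S$ be a projective klt variety, and let $\cF$ be a weakly positive reflexive sheaf with $c_1(\cF)\cdot H^{\dim S-1}=0$. Then the reflexive pull-back of $\cF$ to some finite quasi-\'etale cover of $S$ is locally free and numerically flat.
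\end{thm}

If $S$ is Fano, this pull-back is trivial. Indeed, a resolution of the cover is rationally connected, so it is simply connected and has $H^1(\cO)=0$.

\section{Uniformization of extremal singularities}

We now prove Theorem~\ref{B}, in five steps. The first three uniformize the cone $X_0$, and the last two return to $X$.

The group $G=\pi_1(X_{0,\reg})$ is finite by \cite{Bra}, since the torus contracts $X_0$ to its vertex. Let $Z=\Spec B\to X_0$ be the corresponding quasi-\'etale cover. After replacing $M$ by a group containing it with finite index, the torus action lifts to $Z$ and commutes with $G$. The normalized volume is multiplied by $|G|$ under this cover \cite[Thm.~1.3]{XZ21}, so $Z$ is a minimal cone. Its smooth locus is simply connected, so the torsion sheaf $\omega_Z$ is trivial. The sequence of Proposition~\ref{extremal} pulls back to an extremal sequence on $Z$. In Steps 1--3, $\cT$ refers to $Z$.

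\subsection*{Step 1: A subsheaf of degree zero}

Let $(W_j)$ be any extremal sequence on $Z$. Let $\Pi\subset M\otimes\R$ be the set of limit points of sequences $\chi_j/k_j$, where $\chi_j$ is a weight of $W_j$. By \eqref{norm} and Proposition~\ref{ss}, the set $\Pi$ is compact, nonempty and annihilated by $\xi$.

Choose $m\ge2$ with $m\equiv1\pmod d$, large enough for Lemma~\ref{linsys} with $e=1$. The saturations of the modules $\sum_{i\ge j}\cF_m(W_i)$ decrease with $j$. Hence they stabilize to a module $\cF\ne0$. For every $j$, this module is generically a finite sum of modules $\cF_m(W_i)$ with $i\ge j$. Multiplying the generators of Proposition~\ref{gen}, we obtain the following statement.
\begin{itemize}
\item[$(*)$] Let $\eta$ be in the Reeb cone and let $\gamma>0$. For large $n$, the module $\cF^{[n]}$ is generically generated by homogeneous elements with $\la\chi,\eta\ra\le n\big((m+d)\max_{\pi\in\Pi}\la\pi,\eta\ra+\gamma\big)$.
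\end{itemize}

We claim that
\begin{equation}\label{degzero}
\deg_\eta\cF=0\qquad\text{for all $\eta$ in the Reeb cone.}
\end{equation}
Apply $(*)$ with $\eta=\xi$ and project to the determinant. This gives nonzero elements of $(\det\cF)^{[n]}$ with weights $\chi_n\le o(n)$ and divisors $E_n$. By \eqref{degsec},
\[ n\deg_\eta\cF=\deg_\eta E_n-\la\chi_n,\eta\ra. \]
Since $\deg_\xi\cF\le0$, we get $0\le\deg_\xi E_n\le\chi_n\le o(n)$, and so $\deg_\xi\cF=0$. By \eqref{compare}, $\deg_\eta\cF=-\lim\la\chi_n,\eta\ra/n$ is a linear function of $\eta$. It is rational at rational points, so it is given by an element of $M\otimes\Q$. This element is killed by $\xi$, which is injective on $M\otimes\Q$. This proves \eqref{degzero}.

It follows that
\begin{equation}\label{maxpi}
\max_{\pi\in\Pi}\la\pi,\eta\ra\ge0\qquad\text{for all $\eta$ in the Reeb cone.}
\end{equation}
Otherwise $(*)$ would give a nonzero element of some $(\det\cF)^{[n]}$ with $\la\chi,\eta\ra<0$, contrary to \eqref{degsec} and \eqref{degzero}.

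\subsection*{Step 2: The module $\cF$ is free}

We first show that $\Pi=\{0\}$. Suppose that $0\ne\pi\in\Pi$. There are nonzero homogeneous tensors $\rho_j$ of orders $l_j$ whose weights, divided by $l_j$, tend to $\pi$. Pass to a subsequence of $(W_j)$ for which $k_j/l_j\to\infty$. For fixed $N\ge1$, the spaces $\rho_j^{\lceil Nk_j/l_j\rceil}W_j$ form an extremal sequence. Its limit set $\Pi'$ lies in $(\Pi+N\pi)/(N+1)$. Choose $\zeta$ with $\la\pi,\zeta\ra<0$. For large $N$, the form $\zeta$ is negative on $\Pi'$. For small $t>0$, the form $\xi+t\zeta$ is then negative on $\Pi'$ and lies in the Reeb cone. This contradicts \eqref{maxpi} for the new sequence.

Now fix $\ell$ and apply $(*)$ with $\eta=\eta_\ell$. Multiplying the generators by monomials in $u_1,u_2,u_3$ brings them to a common degree, at most $\gamma n+O(1)$. Thus $\cF_\ell$ is weakly positive on $S_\ell$. It has degree zero by \eqref{degzero}. By Theorem~\ref{flat}, it becomes trivial on a quasi-\'etale cover of $S_\ell$.

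This cover splits over a big open subset of $Z_\reg\times\A^3$, because such a subset is simply connected. Hence $\cF[u_1,u_2,u_3]$ is free, and $\cF$ is a free graded module. The weights of a homogeneous basis are nonnegative and add up to $-\deg_\xi\cF=0$. So $\cF$ has a basis of weight zero.

\subsection*{Step 3: The cone $X_0$ is a quotient of affine space}

We use the following observation. Let $I$ be a finite-dimensional vector space placed in weight zero, and let $\cG\subset I\otimes B$ be a reflexive graded submodule with $\deg_\xi\cG\ge0$. Then
\begin{equation}\label{const}
\cG=I'\otimes B\qquad\text{for a subspace }I'\subset I.
\end{equation}
Indeed, every nonzero Pl\"ucker coordinate $\det\cG\to B$ has a divisor of degree at most zero, so it is an isomorphism. The ratios of these coordinates lie in $B_0=\C$. Thus $\cG\subset I'\otimes B$ for a subspace $I'$ of dimension $\rk\cG$, and the two modules agree in codimension one.

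Let $I_a$ be the part of weight zero of $\Sym^{[am]}\cT$. The image of $I_a\otimes B\to\Sym^{[am]}\cT$ has degree at most zero by Proposition~\ref{ss}. By \eqref{const}, its kernel has the form $I'\otimes B$, so it is zero. Hence $I_aB$ is a free submodule of degree zero. It is saturated, again by Proposition~\ref{ss}. By Step 2 it contains all products of $a$ elements of $\cF$.

Consider the map given by multiplication,
\[ I_{m-1}\otimes B\longrightarrow\Hom\big(\Sym^{[m]}\cT,\ \Sym^{[m^2]}\cT/I_mB\big). \]
Recall that $\cT^\vee\cong\bigwedge^{[d-1]}\cT$. So, in codimension one, the target is the quotient of a direct summand of some $\cT^{[k]}$ by a submodule of degree zero. Its graded submodules therefore have degree at most zero. By \eqref{const}, the kernel is $I'\otimes B$ for some $I'\subset I_{m-1}$.

This kernel is not zero. By Lemma~\ref{linsys}, applied at a general point, there is $0\ne s\in\Sym^{[m-1]}\cT$ with $s\cT\subset\cF$. At the generic point we then have
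\[ s^m\in s^{m-1}\Sym^{m-1}\cT\subset I_{m-1}B,\qquad s^m\Sym^m\cT\subset I_mB. \]
Choose $0\ne b\in I'$. Multiplication by $b$ embeds $\Sym^{[m]}\cT$ in $I_m\otimes B$. By \eqref{const}, the module $\Sym^{[m]}\cT$ is free with a basis of weight zero.

Since $m\equiv1\pmod d$, the representation $\Sym^m\C^d$ of $\mathrm{SL}_d$ is faithful. So $\C^d$ is a direct summand of one of its tensor powers. As $\det\cT\cong B$, the module $\cT$ is a direct summand of a reflexive tensor power of $\Sym^{[m]}\cT$. It is therefore free with a basis of weight zero.

A klt variety with locally free tangent sheaf is smooth \cite[Thm.~6.1]{GKKP}. Hence $B$ is a polynomial ring in homogeneous variables. These have weight $1$, because $\cT$ is generated in weight zero. We conclude that
\[ X_0=V/G,\qquad V=\C^d, \]
with the standard grading, where $G$ acts linearly and freely in codimension one. In particular, $v$ takes integer values.

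\subsection*{Step 4: Extension of constant tensors}

Shrink $X$ to an affine neighborhood of $x$, and set
\[ \cX=\Spec\bigoplus_{j\in\Z}\{f\in\cO(X)\mid v(f)\ge j\}\,t^{-j}. \]
Then $t\colon\cX\to\A^1$ is a flat $\C^*$-equivariant family of normal varieties. Its central fibre is $X_0$ and its other fibres are $X$. Let $\cX^\circ$ be the smooth locus of $t$. A regular tensor $\sigma$ becomes regular on all of $X_\reg$ after multiplication by a function equal to $1$ at $x$. By \eqref{eval}, $\tilde\sigma=t^{-v(\sigma)}\sigma$ is then a relative tensor on $\cX^\circ$ which restricts to $\ini(\sigma)$.

Let $(W_j)$ and $c$ be given by Proposition~\ref{extremal}. Choose a new integer $m$, divisible by $|G|$ and large enough for Lemma~\ref{linsys} with $e=2|G|$. Then choose $j$ so large that $k=k_j\ge k_0$ and $\eps_j(m+d)<1$. The space $W_j$ is spanned by finitely many initial forms $\bar\sigma_a=\ini(\sigma_a)$. These are $G$-invariant polynomials in $(z,p)\in V\times V^\vee$, of degree $k$ in $p$ and of degree at most $\eps_jk$ in $z$. Their coefficients with respect to $z$ span a $G$-stable space $W'$ of forms in $p$, with $\dim W'\ge ck^{d-1}$.

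\emph{We claim that every $G$-invariant $q\in F_m(W')$ extends to a relative tensor on $\cX^\circ$.}

Let $\mathbb B\subset V$ be a ball, and suppose that $\lambda r<1$. Polynomials $f$ of degree at most $r$ satisfy
\[ \int_{\mathbb B}|f|^{-2\lambda}\le C\|f\|^{-2\lambda} \]
with $C$ independent of $f$. To see this, restrict $f$ to the lines through a point where $|f|$ is maximal on $\overline{\mathbb B}$, factor it, and use H\"older's inequality. For each $p$, apply this with $\lambda=(m+d)/k$ to the polynomial $\bar\sigma_a(\cdot,p)$ of largest norm. The square of that norm is comparable to $\sum|\sigma'(p)|^2$, where $\sigma'$ runs over a basis of $W'$. By \eqref{polar},
\[ \int_{\mathbb B\times V^\vee}|q(p)|^2\Big(1+\sum_a|\bar\sigma_a(z,p)|^2\Big)^{-(m+d+1)/k}<\infty. \]

Let $\Omega\Subset\cX$ be a Stein neighborhood of the vertex of $X_0$. Let $h$ be a regular function on $\cX$ which vanishes on $\cX\setminus\cX^\circ$ but not identically on $X_0$. The relative cotangent bundle over $\Omega\setminus\{h=0\}$ is a Stein manifold. Its canonical bundle is trivialized by the product of $dt$ and the symplectic volume form of the fibres of $t$. Apply Theorem~\ref{ot} with
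\[ \varphi=\frac{m+d+1}k\log\Big(1+\sum_a|\tilde\sigma_a|^2\Big). \]
We obtain a holomorphic extension of $q$. It extends across $\{h=0\}\cap\cX^\circ$, since $\varphi$ is locally bounded there. Its Taylor term of degree $m$ in $p$ is a holomorphic relative tensor on $\Omega\cap\cX^\circ$ which restricts to $q$.

Let $\mathscr S$ be the reflexive extension to $\cX$ of $\Sym^mT_{\cX^\circ/\A^1}$. We have shown that the class of $q$ in the cokernel of $\mathscr S\to\Sym^{[m]}T_{X_0}$ vanishes analytically at the vertex. By faithful flatness it vanishes in the algebraic stalk. The cokernel is a graded module, so the class is zero. This proves the claim.

Finally, $F_m(W')$ is $G$-stable and contains a nonzero multiple of the complete system of degree $2|G|$. So it separates $1$-jets simultaneously at all points of a general $G$-orbit in $\PP^{d-1}$. The stabilizer of a point of this orbit consists of scalars, which act trivially in degree $m$. Averaging over $G$, we find invariant forms $q_1,\dots,q_d\in F_m(W')$ with
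\begin{equation}\label{jac}
\det(\partial q_a/\partial p_i)\ne0.
\end{equation}

\subsection*{Step 5: The degeneration is trivial}

Write $U=X_{0,\reg}=V^\circ/G$, where $V^\circ$ is the locus on which $G$ acts freely. Let $U_n$ be the subscheme $\{t^{n+1}=0\}$ of $\cX^\circ$. We show by induction that the deformations $U_n$ of $U$ have compatible trivializations.

Assume that $U_{n-1}$ has been trivialized. On the members of an affine cover of $U$, the trivialization extends to $U_n$. Two such extensions differ by $1+t^n\tau_{\alpha\beta}$, and the class $\tau\in H^1(U,T_U)$ of this cocycle is the obstruction to a global extension. In the local trivializations, expand in powers of $t$ the extension of $q_a$ found in Step 4. The coefficients of $t^n$ differ on overlaps by $\pm\mathcal L_{\tau_{\alpha\beta}}q_a$. Hence the Lie derivative $\mathcal L_\tau q_a$ vanishes in $H^1(U,\Sym^mT_U)$.

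Pull back to $V^\circ$, and write $\tau=\sum\tau_lp_l$ with $\tau_l\in H^1(V^\circ,\cO)$. As $q_a$ does not depend on $z$, the vanishing reads
\[ \sum_i\frac{\partial q_a}{\partial p_i}\cdot\frac{\partial\tau}{\partial z_i}=0\quad\text{in }H^1(V^\circ,\cO)\otimes_\C\C[p],\qquad a=1,\dots,d. \]
This module is free over $\C[p]$, so \eqref{jac} gives $\partial\tau_l/\partial z_i=0$ for all $i$ and $l$. The annihilator of $\tau_l$ in $\C[z]$ is therefore stable under all partial derivatives. It is nonzero, because $H^1(V^\circ,\cO)$ is supported on $V\setminus V^\circ$. So it contains $1$, and $\tau=0$. This completes the induction.

Since $X_0$ is normal and the family is flat, we have $\cO(U_n)=\cO(\cX)/(t^{n+1})$. So the formal completion of $\cX$ along $X_0$ is a trivial family. By Artin approximation \cite{Art}, $\cX\to\A^1$ is analytically a product near the vertex. The vertex lies in the closure of the curve $\{x\}\times\C^*$. Hence $(X,x)$ is isomorphic to the germ of $V/G$ at some point. This proves Theorem~\ref{B}. \qed

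\section{Characterization of quotient singularities}

We prove Corollary~\ref{C} as a cycle of implications. By Theorem~\ref{A} and \cite[Cor.~1.4]{XZ21}, we always have
\begin{equation}\label{chain}
\sd(x,X)\le\theta(x,X)\le1/|\pi_1^{\reg}(x,X)|.
\end{equation}

\subsection*{(1) $\Rightarrow$ (2)} Apply Theorem~\ref{B}.

\subsection*{(2) $\Rightarrow$ (3)} This is essentially the computation of \cite{BJN}. Write $\widehat R=\C[[V]]^G$, where $G$ contains no reflection, so that $G=\pi_1^{\reg}(x,X)$. The continuous operators of order at most $k$ on $\widehat R$ form the module $\widehat R\otimes_RD^k$. They include the $G$-invariant operators with constant coefficients of order at most $k$. These are dual to the invariant polynomials of degree at most $k$. Hence $\sd(x,X)\ge1/|G|$, and \eqref{chain} gives equality.

\subsection*{(3) $\Rightarrow$ (1)} This is immediate from \eqref{chain}. \qed

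\end{document}
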